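\documentclass[11pt]{article}

\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title{Exact Thresholds for Products of Differences over Arbitrary Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\rho$ be the order of the largest proper subfield of odd index in $\F_q$, with $\rho=1$ if there is none. We prove that, for $A\subseteq\F_q$ and large $q$,
\[
\abs A>\max\{q^{1/2+\eps},\sqrt{q\rho}\}
\quad\Longrightarrow\quad
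\abs{(A-A)(A-A)}\ge q-q^{1-c(\eps)}.
\]
The bound $\sqrt{q\rho}$ is exact: whenever it is the larger term, the conclusion fails for a set of precisely that size. We also find the threshold for $\abs{(A-A)(A-A)}>q/2$, to the same precision, unless $q$ is a cube and not a fifth power. In that remaining case $\abs A>q^{7/12+\eps}$ suffices. Zhi had obtained the exponent $375/563$ for this problem.
\end{abstract}

\section{Introduction}

The set of products of differences of $A\subseteq\F_q$ is
\[
(A-A)(A-A)=\{(a-b)(c-d):a,b,c,d\in A\}.
\]
We ask how large $A$ must be for this set to occupy most of the field. Every finite field contains sets of any prescribed order of magnitude with $\abs{A-A}\le2\abs A$, so no exponent below $1/2$ is possible.

Hart, Iosevich, and Solymosi \cite{HIS} showed that the whole field is covered when $\abs A>Cq^{3/4}$. Bennett, Hart, Iosevich, Pakianathan, and Rudnev \cite{BennettEtAl} obtained a positive proportion at the exponent $2/3$. Murphy and Petridis \cite{MP} were the first to go below $2/3$ in all finite fields, covering more than half of the field at every exponent above $2/3-1/13542$. Zhi \cite{Zhi} lowered this to $375/563=2/3-1/1689$.

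More is known when $q=p$ is prime. The exponents $5/8$ and $3/5$ were reached in \cite{Petridis} and \cite{MPRRS}. Recently Lewko \cite{Lewko} and Miao and Xie \cite{MiaoXie} proved the Szemer\'edi--Trotter theorem over $\F_p$, and the distance theorem of Pham, Shen, Tran, and Xue \cite{PSTX} gives $\gg p/\log p$ products once $\abs A^2\ge Cp\log p$. Over an extension field, Lewko's bound for $m$ points and $n$ lines has a term $mn/p$ that depends on the characteristic. It therefore does not reach the sets considered here.

We show that the answer in a general field is determined by its subfields of odd index. Let $\rho(q)$ be the largest order of a subfield of $\F_q$ whose index is odd and at least $3$. Define $\rho'(q)$ in the same way with $5$ in place of $3$. Each is taken to be $1$ if there is no such subfield.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $c>0$ and $q_0$ such that, if $q\ge q_0$ and $A\subseteq\F_q$ satisfies
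\[
\abs A>\max\bigl\{q^{1/2+\eps},\sqrt{q\rho(q)}\bigr\},
\]
then
\[
\abs{(A-A)(A-A)}\ge q-q^{1-c}.
\]
If $\rho(q)>1$, then some set of size $\sqrt{q\rho(q)}$ has at most $(1/2+O(1/\rho(q)))q$ products of differences.
\end{theorem}

For the conclusion studied in \cite{MP,Zhi}, the subfield of index three is a weaker obstruction.

\begin{theorem}\label{thm:half}
Let $\eps>0$ and $q\ge q_0(\eps)$. Suppose that $A\subseteq\F_q$ satisfies
\[
\abs A>\max\bigl\{q^{1/2+\eps},\sqrt{q\rho'(q)}\bigr\},
\]
and also $\abs A>q^{7/12+\eps}$ if $q$ is a cube. Then $\abs{(A-A)(A-A)}>q/2$. If $\sqrt{q\rho'(q)}\ge q^{1/2+\eps}$, this conclusion fails for some set of size $\sqrt{q\rho'(q)}$.
\end{theorem}

Thus, for large $q$, more than half of the field is covered whenever $\abs A>q^{3/5}$, and for fifth powers the strict inequality is necessary. In all other fields $\abs A>q^{7/12+\eps}$ is enough, and $\abs A>q^{4/7}$ is enough if $q$ is not a cube either. If $q=p^d$ and $d$ has no odd prime factor below $1/(2\eps)$, then $\abs A>q^{1/2+\eps}$ already gives almost the whole field, however large the subfields of even index are. We do not know whether $7/12$ is optimal for cubes. By Remark~\ref{rem:cubes}, lowering it would improve the exponent $3/4$ of \cite{HIS}.

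The proof counts only those pairs of elements of $A$ that do not lie on a rich line over a subfield. Proposition~\ref{prop:pairs} gives a bound of Szemer\'edi--Trotter strength for such pairs. Its starting point is the dual form of Lewko's interpolation and multiplicity argument \cite{Lewko}, combined with degree reduction by sampling as in Guth and Katz \cite{GuthKatz}. If there are too many rich lines, the resulting polynomial depends on the slope only through a high Frobenius power. We then treat suitable Frobenius powers as independent variables, as in Bombieri's version of Stepanov's method \cite{Bombieri}. Differentiation shows that the points on a typical rich line lie in an affine $\F_p$-space, whose product with a tangent space of the set of slopes is small. The linear Kneser theorem \cite{HLX} turns this into a subfield.

Subfields of even index account for few pairs once $\abs A>q^{1/2+\eps}$. A subfield of odd index matters only if $A$ concentrates on an affine subspace of size $\sqrt{q\rho}$. In that case one point of $A$ outside the subspace is enough, which is why the threshold is exact.

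Section~\ref{sec:prelim} contains the quoted results and four elementary lemmas. Section~\ref{sec:structure} proves the estimate for pairs, and Section~\ref{sec:mainproof} deduces both theorems.

\section{Preliminaries and subfield-line estimates}\label{sec:prelim}

Throughout, $F=\F_q$ and $q=p^d$. Implicit constants may depend on $\eps$ and on other fixed exponents, and $q$ is large in terms of these. We write $X\lesssim Y$ for $X\ll Y(\log q)^{O(1)}$. For $w\in F$ we put $w^{[u]}=w^{p^u}$. For $V,W\subseteq F$, the $\F_p$-span of the products $vw$ is denoted by $\langle VW\rangle$. A \emph{pair} is always an ordered pair of distinct points.

\begin{lemma}[Hou--Leung--Xiang \cite{HLX}]\label{lem:kneser}
Let $V,W$ be nonzero $\F_p$-subspaces of $F$, and let $E$ be the subfield $\{x:x\langle VW\rangle\subseteq\langle VW\rangle\}$. Then
\[
\abs{\langle VW\rangle}\ge\abs{\langle EV\rangle}\,\abs{\langle EW\rangle}/\abs E.
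\]
\end{lemma}

\begin{lemma}[Murphy--Petridis {\cite[Theorem~E]{MP}}]\label{lem:MP}
Let $q=r^3$. If $A$ lies in a two-dimensional $\F_r$-subspace of $F$ and $\abs A>\sqrt2\,q^{7/12}$, then $\abs{(A-A)(A-A)}>q/2$.
\end{lemma}

\begin{lemma}[Tangent spaces]\label{lem:tangent}
Let $E$ be a finite field and let $Z\subseteq E^m$ be the common zero set of some polynomials of degree at most $D$. The number of points of $Z$ at which their Jacobian has a kernel of cardinality at most $y$ is $O_{m,D}(y)$.
\end{lemma}

\begin{proof}
Such a point lies on a geometric component of some dimension $i$ with $\abs E^i\le y$. A component of dimension $i$ and degree $\delta$ has at most $\delta\abs E^i$ rational points. By B\'ezout's theorem the degrees of the components sum to at most $D^m$.
\end{proof}

The next lemma adapts the use of Dirichlet's theorem for sparse polynomials in \cite{CFKLLS}.

\begin{lemma}[Sparse additive equations]\label{lem:sparse}
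Let $0<\delta<1$, $0\le\sigma<t<d$, and $S\subseteq\{0,\dots,\sigma\}$. Suppose that an equation
\[
v^{[t]}=\sum_{s\in S}c_sv^{[s]},\qquad c_s\in F^\ast,
\]
has at least $p^\sigma q^\delta$ solutions in $F$. Then there is a positive integer $m\ll_{\abs S,\delta}1$ such that $m(t-s)\equiv0\pmod d$ for every $s\in S$.
\end{lemma}

\begin{proof}
By the Moore determinant, the vectors $(v^{[i]})_{i\in\Z/d}$ formed from the solutions span an $F$-space of dimension at least $\sigma+\delta d$. Its elements $(v_i)$ satisfy
\begin{equation}\label{eq:recurrence}
v_{i+t}=\sum_{s\in S}c_s^{[i]}v_{i+s}\qquad(i\in\Z/d).
\end{equation}
Dirichlet's theorem gives a bounded $m\ne0$ and integers $\eta_u\equiv mu\pmod d$ with $\abs{\eta_u}\le\delta d/3$, for $u\in S\cup\{t\}$. It suffices to show that these integers are equal. If they are not, then after changing signs we may assume that $\eta:=\max\eta_u>\eta_t$.

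Put $h=\gcd(m,d)$. For $j\in h\Z$, the set $C_j=\{i:mi\equiv j\}$ is a progression of $h$ terms with difference $d/h$. Prescribe $(v_i)$ on the sets $C_j$ with $0\le j<\eta-\min\eta_u$; this takes at most $2\delta d/3$ coordinates. For each subsequent $j<d$, the equations \eqref{eq:recurrence} with $i\in C_{j-\eta}$ form a recurrence along $C_j$ of order at most $\sigma h/d$, whose remaining terms have already been determined. The dimension is therefore at most $2\delta d/3+\sigma$, a contradiction.
\end{proof}

In the last two lemmas, $X$ is a subset of a finite vector space over a field $E$ of order $r$. For $f:E^{j+1}\to[0,\infty)$, let $f(\ell)$ be the sum of $f$ over a line $\ell$. Each point is on at most $2r^j$ lines and two points are on exactly one, so $\sum_\ell(f(\ell)-r^{-j}\|f\|_1)^2\le2r^j\|f\|_2^2$. Hence
\begin{equation}\label{eq:variance}
\sum_{\ell:\ f(\ell)\ge2r^{-j}\|f\|_1}f(\ell)^2\le8r^j\|f\|_2^2.
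\end{equation}
The first lemma is in the spirit of the radial projection estimates of \cite{LPT,BLP}.

\begin{lemma}[Few pairs lie on rich lines]\label{lem:radial}
For $j\ge1$, at most $18r^j\abs X$ pairs of $X$ span a line containing more than $2r^{-j}\abs X$ points of $X$.
\end{lemma}

\begin{proof}
We may assume $\abs X\le r^{j+1}$. By averaging, there is a linear map to $E^{j+1}$ whose fibre-counting function $f$ on $X$ satisfies $\|f\|_2^2\le\abs X+r^{-j-1}\abs X^2\le2\abs X$. At most $\|f\|_2^2$ pairs are collapsed by this map. The other pairs in question are counted by \eqref{eq:variance}.
\end{proof}

\begin{lemma}[Concentration on a subspace]\label{lem:beck}
Let $M\ge8$. Suppose that $\eta\abs X^2>0$ pairs of $X$ span lines containing more than $M$ points of $X$, and that no affine subspace of dimension at most $j$ contains more than $\eta\abs X/64$ points of $X$. Then $\abs X\ge(\eta M/512)^{j+1}$. If $j=2$ and $\abs X\le r^2$, then also $\eta M^2\le2^{14}r$.
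\end{lemma}

\begin{proof}
Consider the lines with $i(\ell):=\abs{X\cap\ell}>M$, and give weight $i(\ell)$ to each incidence on $\ell$. Repeatedly delete any point of remaining weight less than $\eta\abs X/4$ and any line with fewer than $i(\ell)/4$ remaining points. At most half of the weight is lost. Each surviving point is joined by surviving lines to at least $\eta\abs X/32$ surviving points.

Let $V$ be an affine subspace of dimension at most $j$ with $m$ surviving points. Some $b\notin V$ is joined to at least $\eta m/64$ of them, and the joining lines are distinct. So the affine span of $V$ and $b$ has at least $\eta Mm/512$ surviving points. Starting from one point and repeating this step proves the first assertion.

For the second, fix a surviving line $\ell_0$. At least $\eta M\abs X/256$ joined pairs $(a,b)$ have $a\in\ell_0$ and $b\notin\ell_0$. For each plane $\pi\supset\ell_0$, let $n_\pi$ be the number of surviving points in $\pi\setminus\ell_0$. Every other surviving line in $\pi$ contains at least $M/8$ of them. If $n_\pi\le Mr/16$, then \eqref{eq:variance} shows that at most $64rn_\pi/M$ of our pairs lie in $\pi$. Thus $\eta M^2>2^{14}r$ would force $n_\pi>Mr/16$ for some $\pi$. One more growth step would then give $\abs X\ge\eta M^2r/2^{13}>r^2$.
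\end{proof}

\section{Frobenius structure in the large-energy case}\label{sec:structure}

Let $P$ be a subset of $F$ or $F^2$. A pair $(z,z')$ of $P$ is \emph{$M$-sparse} if
\[
\abs{P\cap(z+E(z'-z))}\le M\qquad\text{for every proper subfield }E<F.
\]

\begin{proposition}[Counting sparse pairs]\label{prop:pairs}
Let $P\subseteq F^2$ have $n\ge q$ points, with at most $\sqrt n$ on any line. Let $\Xi\subseteq F$, $M\ge1$, and $0<\eps<1$. The number of $M$-sparse pairs of $P$ with slope in $\Xi$ is
\[
\ll q^\eps\left((M\abs\Xi)^{1/2}n^{3/2}+\frac{\abs\Xi n^2}q\right).
\]
\end{proposition}

The proof occupies this section. Put $K=q^{\eps/2}$. By dyadic decomposition, it suffices to bound $J\abs\cL$, where $\cL$ is a family of lines with slopes in $\Xi$, each containing between $k$ and $2k$ points of $P$ and between $J$ and $2J$ sparse pairs. Trivially
\begin{equation}\label{eq:trivial}
J\abs\cL\ll k^2\abs\cL\le\abs\Xi nk.
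\end{equation}
We may therefore assume that
\begin{equation}\label{eq:large}
k\ge Kn/q,\qquad k^2\abs\cL\ge K\abs\Xi^{1/2}n^{3/2}.
\end{equation}
We shall prove
\begin{equation}\label{eq:goal}
J\abs\cL\lesssim KMn^2/k.
\end{equation}
The geometric mean of \eqref{eq:trivial} and \eqref{eq:goal} gives the proposition.

\subsection*{Interpolation and the Frobenius form}

Pigeonhole the points according to the number of lines of $\cL$ through them, and then repeatedly delete points and lines whose degree is below a quarter of the initial average. This gives $P_0\subseteq P$ and $\cL_0\subseteq\cL$ such that each point of $P_0$ is on between $\mu$ and $8\mu$ lines of $\cL_0$, each line of $\cL_0$ has at least $k_0\gtrsim k$ points of $P_0$, and $\mu\abs{P_0}\gtrsim k\abs\cL$. Set
\[
\theta=\frac\mu{\abs\Xi}\le1,\qquad e=\left\lceil\frac{Kn}{k\mu}\right\rceil.
\]
Counting along the lines through one point gives $k\mu\le2n$. Together with \eqref{eq:large} and $k\le\sqrt n$, this yields
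\begin{equation}\label{eq:parameters}
\theta\mu\gtrsim\frac{K^2n}{k^2}\ge K^2,\qquad \frac K2\le e\lesssim\frac{\theta k}K.
\end{equation}

We write lines as $y=ax+b$, and use this equation to identify $F[x,a,b]$ with $F[x,y,a]$. For $H\in F[x,a,b]$, let $P_H$ be the set of $(x,y)\in P$ for which $H(x,a,y-ax)$ is the zero polynomial in $a$.

\begin{lemma}[An irreducible interpolant]\label{lem:interpolant}
There are an irreducible $G\in F[x,a,b]$ and a nonempty set $P'\subseteq P_G$ with
\[
\deg_xG\le e,\qquad \Delta:=\deg_{a,b}G\lesssim n/k,\qquad\abs{P'}\gtrsim k\Delta,
\]
such that each $z\in P'$ lies on at least $\mu/2$ lines $\ell\in\cL$ satisfying $\abs{(P\setminus P_G)\cap\ell}\le e$.
\end{lemma}

\begin{proof}
For any $H$ and any $z\in P\setminus P_H$, we have
\begin{equation}\label{eq:multiplicity}
\sum_{\ell\in\cL,\ \ell\ni z}\bigl(\abs{P_H\cap\ell}-\deg_xH\bigr)_+\le\deg_{a,b}H.
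\end{equation}
Indeed, if $\ell$ has coordinates $(a,b)$, then the coefficient of $\zeta^i$ in $H(x,a+\zeta,b-\zeta x)$ has degree at most $\deg_xH+i$ in $x$ and vanishes on $P_H\cap\ell$. It is therefore zero for $i<\abs{P_H\cap\ell}-\deg_xH$. Counting the roots of $H$ along the pencil through $z$ proves \eqref{eq:multiplicity}.

Sample $P_0$ with probability $4e/k_0$. By the inequalities of Chernoff and Markov, some sample has at most $8e\abs{P_0}/k_0$ points and has at least $2e$ on each line of $\cL_0$. Let $\Delta_0=\lceil16\abs{P_0}/k_0\rceil$. The polynomials with $\deg_x\le e$ and $\deg_{a,b}\le\Delta_0$ form a space of dimension $(e+1)\binom{\Delta_0+2}2$, and each point imposes $\Delta_0+1$ conditions. Hence $P_H$ contains the sample for some nonzero $H$ in this space. Since $\mu e>\Delta_0$, \eqref{eq:multiplicity} gives $P_0\subseteq P_H$.

Factor $H$ into irreducibles $G_i$ with degrees $(e_i,\Delta_i)$. Assign each $z\in P_0$ to a factor with $z\in P_{G_i}$. Let $m_i(\ell)$ and $m_i'(\ell)$ be the numbers of points of $P\cap\ell$ inside and outside $P_{G_i}$. Summing \eqref{eq:multiplicity} gives
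\[
\sum_{\ell\in\cL_0}\sum_i(m_i(\ell)-e_i)_+\,m_i'(\ell)\le n\Delta_0.
\]
Call an incidence between $z\in P_0$ and $\ell\in\cL_0$ bad if $m_i'(\ell)>e$ for the factor assigned to $z$. Separating the cases $m_i(\ell)\le2e_i$ and $m_i(\ell)>2e_i$, we see that the number of bad incidences is at most
\[
2e\abs{\cL_0}+2n\Delta_0/e\lesssim\mu\abs{P_0}/K.
\]
So at least half of the points of $P_0$ have at least $\mu/2$ incidences that are not bad. Some factor $G_i$ is assigned a nonempty set of at least $\abs{P_0}\Delta_i/(2\Delta_0)\gtrsim k\Delta_i$ of these points.
\end{proof}

For each $z\in P'$ choose exactly $\lceil\mu/2\rceil$ such lines, and let $\Xi_z$ be their set of slopes. We call the chosen $(z,\ell)$ \emph{flags}. From now on, an \emph{incidence} is any $(z,\ell)$ such that $\ell$ occurs in a flag and $z\in P_G\cap\ell$. Each such line has at least $k-e>e$ incidences, so $G$ vanishes identically on it. ``Almost every flag'' means all but a proportion $\lesssim K^{-1/4}$.

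\begin{lemma}[Frobenius form]\label{lem:frobenius}
There are $Q=p^\tau\gtrsim k$ and an irreducible $g\in F[x,y,\alpha,\beta]$ such that $G=g(x,y,a^Q,b^Q)$ and
\[
\deg_{x,y}g\le e,\qquad1\le f:=\deg_{\alpha,\beta}g\le\Delta/Q\lesssim\theta\mu/K^2.
\]
Suppose that $h\in F[x,y,\alpha,\beta]$ has corresponding degrees at most $K^{1/2}e$ and $K^{1/2}f$. If $h(x,y,a^Q,b^Q)$ vanishes on a proportion at least $\theta K^{-1/4}$ of the flags, then $g\mid h$. Finally, $g_y\ne0$ and $g_\beta\ne0$.
\end{lemma}

\begin{proof}
B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$ over $F(a)$ shows that
\begin{equation}\label{eq:bezout}
\abs{P_G\cap P_H}\le e\deg_bH+\Delta\deg_xH\qquad\text{if }G\nmid H.
\end{equation}
Since $G$ is irreducible and vanishes on two distinct lines, it is not in $F[x,y]$. Let $Q$ be the largest power of $p$ with $G\in F[x,y,a^Q]$.

Using $y^Q=a^Qx^Q+b^Q$, write each $H\in F[x,y,a^Q]$ uniquely as $h(x,y,a^Q,b^Q)$ with $\deg_yh<Q$. Then
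\begin{equation}\label{eq:degrees}
\deg_{x,y}h=\deg_xH,\qquad Q\deg_{\alpha,\beta}h\le\deg_{a,b}H.
\end{equation}
To see this, substitute $y=ax+b$. The terms containing $y^j$ have total degree in $(a,b)$ congruent to $j$ modulo $Q$, and their leading coefficients in $x$ have degree in $a$ congruent to $j$. So there is no cancellation between different $j$.

Let $g$ represent $G$; it is irreducible by uniqueness. The derivative of $G$ with respect to $a^Q$, with $x,y$ fixed, is represented by $g_\alpha-x^Qg_\beta$. This derivative is nonzero, is not divisible by $G$, and vanishes along the pencil of each point of $P_G$. Hence \eqref{eq:bezout} gives $k\Delta\lesssim(2e+Q)\Delta$, and so $Q\gtrsim k$. The bounds on $f$ follow from \eqref{eq:degrees} and \eqref{eq:parameters}.

Now let $h$ be as in the statement and put $H=h(x,y,a^Q,b^Q)$. For $\gg\theta K^{-1/4}\abs{P'}\gtrsim K^{3/4}e\Delta$ points $z\in P'$, it vanishes at $\gg\theta K^{-1/4}\mu$ slopes in $\Xi_z$. This exceeds $K^{1/2}f$, so these points lie in $P_H$. The right side of \eqref{eq:bezout} is at most $3K^{1/2}e\Delta$. Thus $G\mid H$, with quotient in $F[x,y,a^Q]$. Since $K^{1/2}e<Q$, uniqueness and \eqref{eq:degrees} give $g\mid h$.

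At every flag, $g_x+ag_y=0$ and $g_\alpha-x^Qg_\beta=0$. If $g_y=0$, then $g\mid g_x$, so $g_x=0$ and $G$ is a $p$th power. If $g_\beta=0$, then likewise $g_\alpha=0$, contrary to the choice of $Q$.
\end{proof}

\subsection*{Frobenius powers as independent variables}

Let $N_0=\lfloor40/\eps\rfloor+3$. We consider sets of integers $U=S\cup T$ with
\[
0\in S\subseteq[0,\tau),\qquad\tau\in T\subseteq[\tau,d),\qquad\abs U\le N_0.
\]
The letters $s$ and $t$ denote elements of $S$ and $T$. Introduce variables $x_s,y_s$ of weight $p^s$ and variables $a_t,b_t$ of weight $p^{t-\tau}$. At an incidence they take the values $x^{[s]},y^{[s]},a^{[t]},b^{[t]}$. For a polynomial $h$ in these variables we use the following terms.

\begin{itemize}[leftmargin=1.5em]
\item Replacing each variable by $x$, $y$, $\alpha$ or $\beta$, respectively, raised to its weight gives $\bar h\in F[x,y,\alpha,\beta]$. We call $h$ a \emph{relation} if $g\mid\bar h$.
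\item The \emph{size} of $h$ is the least $\Lambda$ such that its weighted degrees in the $S$-variables and the $T$-variables are at most $\Lambda e$ and $\Lambda f$.
\item The \emph{load} of $h$ at $s$ is its weighted degree in the $S$-variables of index less than $s$, divided by the weight of $x_s$. The load at $t$ is defined in the same way using the $T$-variables.
\item The restriction $h|_\ell\in F[x_S]$ is obtained by setting $y_s=a^{[s]}x_s+b^{[s]}$ and $(a_t,b_t)=(a^{[t]},b^{[t]})$. The restriction $h|_z\in F[a_T]$ is obtained by setting $(x_s,y_s)=(x^{[s]},y^{[s]})$ and $b_t=y^{[t]}-x^{[t]}a_t$.
\end{itemize}

Size and load are subadditive under multiplication, and differentiation does not increase them. The map $h\mapsto\bar h$ is injective on polynomials with all loads below $1$. We write $\partial_s,\partial_t$ for derivatives of restrictions with respect to $x_s,a_t$. Before restriction, these are the operators
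\[
D_s=\partial_{x_s}+a^{[s]}\partial_{y_s},\qquad D_t=\partial_{a_t}-x^{[t]}\partial_{b_t}.
\]
Three facts will be used repeatedly.

\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=3em]
\item A relation vanishes at every incidence. Any other polynomial of size at most $K^{1/2}$ vanishes on a proportion less than $\theta K^{-1/4}$ of the flags.
\item If a relation $h$ has all loads below $1$, then $h|_\ell=0$ and $h|_z=0$ for every incidence. If its load at one index $u$ is below $1$, then $D_uh=0$ at every incidence.
\item A nonzero polynomial in $x_S$, with all loads below $1$ and size at most $K^{1/2}$, vanishes at $o(k)$ points of a line. Such a polynomial in $a_T$ vanishes at $o(\mu)$ slopes.
\end{enumerate}

Here (F1) is Lemma~\ref{lem:frobenius}, and the rest follows from injectivity and the bounds on $e$ and $f$. For the second part of (F2), with $u=s>0$ say, replace the $S$-variables of smaller index by powers of $x_0,y_0$ and those of larger index by powers of $x_s,y_s$, preserving weights. This does not change $D_sh$ at an incidence, and the new restriction to $\ell$ is zero. When $s=0$ only the second replacement is needed.

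These facts are symmetric under the duality that rewrites $y=ax+b$ as $b=(-x)a+y$ and exchanges $S$ with $T$. We use this symmetry through Lemma~\ref{lem:degreeone}.

Write $h_s=\partial h/\partial y_s$ and $h_t=\partial h/\partial b_t$. A relation is \emph{light} if its size is at most $K^{1/8}$ and its loads are at most $1/10$. It is \emph{active} at $u$ if $h_u$ is not a relation.

\begin{lemma}[Relations with small loads]\label{lem:exist}
Let $0<\gamma_u\le1/10$ for $u\in U$, with $\prod_u\gamma_u^{-1}\ll K^{1/20}$. There is a nonzero relation of size $\ll\prod_u\gamma_u^{-2}$ whose load at each $u$ is at most $\gamma_u$. A relation of least total degree with these properties is active somewhere, and both of its partial derivatives vanish identically at every index where it is inactive.
\end{lemma}

\begin{proof}
Modulo $g$, the polynomials in $F[x,y,\alpha,\beta]$ with degrees at most $(\Lambda e,\Lambda f)$ span a space of dimension $O(\Lambda^3e^2f^2)$.

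There are $\gg\Lambda e\prod_s\gamma_s$ integers $0\le i\le\Lambda e/2$ such that $i\bmod p^s\le\gamma_sp^s/2$ for all $s$. Indeed, each of these conditions, including the upper bound on $i$, is implied by upper bounds on individual base-$p$ digits, at the cost of a constant factor in density. Events of this kind are positively correlated. The same count applies to $T$. We obtain $\gg\Lambda^4e^2f^2\prod_u\gamma_u^2$ monomials with the required loads and size at most $\Lambda$. When $\Lambda$ is a large multiple of $\prod_u\gamma_u^{-2}$, a nontrivial combination of them is a relation.

Let $h$ have least total degree. If it is inactive at $u$, then both partial derivatives at $u$ are relations by (F1) and (F2), so they are zero. If this held for every $u$, then $h$ would be the $p$th power of a smaller relation.
\end{proof}

Let $h$ be a light relation active at $s$ and $t$. At an incidence where $h_sh_t\ne0$, define
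\[
\psi_s=-(h_{x_s}/h_s)|_z\in F(a_T),\qquad\phi_t=(h_{a_t}/h_t)|_\ell\in F(x_S).
\]
(The first formula needs only activity at $s$, and the second only at $t$.) By (F2), their values at the incidence are $a^{[s]}$ and $x^{[t]}$. If $h'$ is any light relation, then $h'_{x_s}h_s-h'_sh_{x_s}$ is a relation by (F1). So (F2) gives $h'_{x_s}|_z=-\psi_sh'_s|_z$, and similarly $h'_{a_t}|_\ell=\phi_th'_t|_\ell$. In particular, $\psi_s$ and $\phi_t$ do not depend on the choice of $h$. Differentiating these identities, we find that at the incidence
\begin{equation}\label{eq:orth}
-h'_s\,\partial_t\psi_s=D_sD_th'=h'_t\,\partial_s\phi_t.
\end{equation}
At incidences, $h_sh_tD_sD_th$ agrees with a fixed cubic expression in the derivatives of $h$. By (F1) and (F3) there are two possibilities. Either $\partial_t\psi_s$ and $\partial_s\phi_t$ take nonzero values at almost every flag, and we write $s\sim t$, or they are identically zero whenever $h_sh_t\ne0$.

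Call $U$ \emph{admissible} if some light relation is active at every index, and the graph on $U$ formed by the edges $s\sim t$ and one extra edge $\{0,\tau\}$ is connected. The relation $g$ shows that $\{0,\tau\}$ is admissible.

\begin{lemma}[Admissible sets]\label{lem:admissible}
If $U$ is admissible, then a light relation that is active somewhere is active everywhere. Moreover, $\abs U<N_0$.
\end{lemma}

\begin{proof}
Activity passes along the edges $s\sim t$ by \eqref{eq:orth}. Since $g_y,g_\beta\ne0$, activity of $h$ at $0$ and activity at $\tau$ are both equivalent to $g^2\nmid\bar h$. This proves the first assertion.

Suppose that $t<t'$ lie in $T$ and that $R=p^{t'-t}<K^{1/20}$. Choose $s\sim t'$. Apply Lemma~\ref{lem:exist} with $\gamma_s=1/(10R)$ and all other $\gamma_u=1/10$. The resulting $h$ is light and active everywhere. The polynomial
\[
h_{a_{t'}}h_t^R-h_{t'}h_{a_t}^R
\]
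vanishes at all incidences and has size $O(R^3)$, so it is a relation. Its load at $s$ is below $1$. Thus (F2) gives $\partial_s\phi_{t'}=\partial_s(\phi_t^R)=0$ at almost every flag, contrary to $s\sim t'$. Hence the gaps in $T$ are at least $\eps d/40$. The same holds in $S$, so $\abs U\le2+40/\eps$.
\end{proof}

The degree of a rational function in one variable means the larger of the degrees of its numerator and denominator in lowest terms. We write $\partial_t^{(i)}$ for the $i$th Hasse derivative in $a_t$.

\begin{lemma}[Fractional linear dependence]\label{lem:mobius}
Let $2\le N\ll1$. Let $h$ be a light relation, active at $s$ and $t$, with load at most $1/(10N)$ at $s$. The following hold at each flag with $h_sh_t\ne0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item If $\partial_t\psi_s$ is identically zero, then so is $\partial_t^{(i)}\psi_s$ for $1\le i<N$.
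\item There are a power $R\ge N-2$ of $p$ and a rational function $\Psi(a_T,w)$, of degree at most one in $a_t$, such that $\psi_s=\Psi(a_T,a_t^R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $h$, replace $(a_t,b_t)$ by $(a_t+\zeta,\,b_t-\zeta h_{a_t}/h_t)$. For $i<N$, the coefficient of $\zeta^i$, multiplied by $h_t^i$, is a polynomial of size $O(K^{1/8})$ with load below $1$ at $s$. It vanishes at almost every flag because $h|_z=0$, so it is a relation. Apply $D_s$ and use (F2). At each incidence with $h_sh_t\ne0$ we obtain
\[
h_{x_s}(\zeta)+a^{[s]}h_s(\zeta)\equiv\zeta\,(\partial_s\phi_t)\,h_t(\zeta)\pmod{\zeta^N},
\]
where $(\zeta)$ indicates restriction to $z$ with $a_t$ increased by $\zeta$.

Put $\psi=\psi_s$ and $\lambda=(h_s/h_t)|_z$. In this congruence we may replace $a^{[s]}$ by $\psi$, and $\partial_s\phi_t$ by $-\lambda\partial_t\psi$, using \eqref{eq:orth}. After multiplication by $(h_sh_t)|_z$, each coefficient is a polynomial in $a_T$ with loads at most $3/10$ and size at most $3K^{1/8}$, and it vanishes on most of $\Xi_z$. By (F3) it is zero. Thus, as rational functions,
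\[
\lambda(\zeta)\bigl(\psi(\zeta)-\psi\bigr)\equiv\zeta\lambda\,\partial_t\psi\pmod{\zeta^N}.
\]
This proves (i). Let $R$ be the least power of $p$ that is at least $N-2$. A rational function killed by $\partial_t^{(i)}$ for $1\le i\le N-3$ depends on $a_t$ only through $a_t^R$. So (ii) follows if $\partial_t\psi=0$.

Suppose that $\partial_t\psi\ne0$. The congruence gives $\partial_t^{(i)}(\lambda\psi)=\psi\,\partial_t^{(i)}\lambda$ for $2\le i<N$. Differentiate this and use $\partial_t\partial_t^{(i)}=(i+1)\partial_t^{(i+1)}$. We get $\partial_t^{(i)}\lambda=\partial_t^{(i)}(\lambda\psi)=0$ for $2\le i\le N-2$. For $\chi=\lambda$ and $\chi=\lambda\psi$, it follows that both $\partial_t\chi$ and $\chi-a_t\partial_t\chi$ are killed by $\partial_t^{(i)}$ for $1\le i\le N-3$. Taking the quotient $\lambda\psi/\lambda$ proves (ii).
\end{proof}

From now on, $U$ is an admissible set of largest cardinality.

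\begin{lemma}[No further Frobenius powers]\label{lem:degreeone}
At almost every flag, all the functions $\psi_s$ and $\phi_t$ have degree at most one in each variable.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $\psi_s$ and $a_t$. Let $\Lambda\ll1$ be an integer bounding the sizes in Lemma~\ref{lem:exist} when all $\gamma_u=1/100$. Lemmas~\ref{lem:exist}--\ref{lem:mobius}, with $N=\Lambda+20$, give $\psi_s=\Psi(a_T,a_t^R)$ with $R\ge\Lambda+18$. We must show that $\Psi$ does not involve $w$. If it does, we may increase $R$ until $\partial\Psi/\partial w\ne0$. Cross-multiplication shows the following.
\begin{quote}
$(\ast)$ Two rational functions of $(a_T,w)$ that agree under $w=a_t^{R'}$ are equal, provided that their degrees in $a_t$ sum to less than $R'$.
\end{quote}
In particular, $\psi_s$ has degree at least $R-1$ in $a_t$. Define $u$ by $p^u=Rp^t$. By the load bound, $u$ is smaller than the next element of $T$, if there is one. By the size bound, $p^u\ll\Delta$, so $u<d$. (In the symmetric case $p^u\ll e$, so $u<\tau$.) There are fewer than $d$ possible values of $u$. We may therefore fix the relations below for each of them in advance, and discard the flags at which an active derivative vanishes.

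\medskip
\noindent\emph{A relation with one more index.}
Let $h'$ be a relation of least degree on $U\cup\{u\}$ given by Lemma~\ref{lem:exist}, with all loads at most $1/100$. Let $p^i$ be the largest power of $p$ dividing every exponent of every variable of $h'$ indexed by $U$. Then $\bar h'$ is a perfect power with exponent $\min\{p^i,R\}$, so it is divisible by that power of $g$. Comparing degrees in $(\alpha,\beta)$ gives $p^i\le\Lambda<R$.

Form $h''$ by taking $p^i$th roots of the coefficients of $h'$, dividing those exponents by $p^i$, and renaming the index $u$ as $u'=u-i>t$. Then $(\bar h'')^{p^i}=\bar h'$. So $h''$ is a light relation on $U\cup\{u'\}$, with load at most $1/(100p^i)$ at $s$. It has a nonzero partial derivative at some index of $U$, and it is active there. Otherwise that derivative would be a relation, and reversing the construction would contradict the minimality of $h'$.

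Substitute $a_{u'}=a_t^{R/p^i}$ and $b_{u'}=b_t^{R/p^i}$ in $h''$. This gives a light relation on $U$, and the substitution commutes with differentiation in the variables indexed by $U$. By Lemma~\ref{lem:admissible}, $h''$ is active throughout $U$. The function $\psi_s''$ that it defines specializes to $\psi_s$, so $(\ast)$ gives
\begin{equation}\label{eq:lift}
\psi_s''=\Psi(a_T,a_{u'}^{p^i}).
\end{equation}

\medskip
\noindent\emph{The two cases.}
Suppose that $i=0$. Then $\partial_u\psi_s''\ne0$ by \eqref{eq:lift}. So the partial derivatives of $h'$ at $u$ are not both zero, and $h'$ is active at $u$. It follows that $s\sim u$. The old edges persist, and hence $U\cup\{u\}$ is admissible. This contradicts the choice of $U$.

Suppose that $i>0$. Then $h'$ is inactive throughout $U$, so it is active at $u$, and $h''$ is active at $u'$. By \eqref{eq:lift}, $\partial_{u'}\psi_s''=0$ but $\partial_{u'}^{(p^i)}\psi_s''\ne0$. This contradicts Lemma~\ref{lem:mobius}(i) with $N=p^i+1$.
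\end{proof}

\subsection*{Linearity and the subfield}

Fix a light relation $h$ on $U$ that has bounded size and is active everywhere. We now use the fact that all slopes belong to the same set $\Xi$.

\begin{lemma}[Linearity along rich lines]\label{lem:linear}
The functions $\psi_s$ are the same for almost all flags. At almost every flag, each $\phi_t$ is a polynomial of total degree at most one.
\end{lemma}

\begin{proof}
Most $z_0\in P'$ have $h_s|_{z_0}\ne0$ for all $s$. By Cauchy--Schwarz, one of them has the property that a proportion $\gg\theta$ of all flags have their slope in $\Xi_{z_0}$. The polynomial $h_{x_s}\cdot(h_s|_{z_0})-h_s\cdot(h_{x_s}|_{z_0})$ vanishes at those flags, so it is a relation by (F1). By (F2), every $\psi_s$ equals the function defined at $z_0$.

In $h$, replace each $(x_s,y_s)$ by $(x_s+\zeta_s,\,y_s+\zeta_s\psi_s(a_T))$. The result vanishes at almost every flag, because $h|_\ell=0$. After clearing at most two denominators $h_s|_{z_0}$, its coefficients of degree at most two in $\zeta$ are therefore relations with loads below $1$. Apply $D_t$ at the incidences of a line whose slope is not a zero of these denominators, and divide by $h_t$. By (F2) and (F3), at almost every flag we have the identity
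\[
\phi_t(x_S+\zeta)-\phi_t(x_S)\equiv-\sum_s\zeta_s\,\kappa_{st}\,(h_s/h_t)|_\ell(x_S+\zeta)
\]
modulo terms of degree three in $\zeta$. Here $\kappa_{st}$ is the value of $\partial_t\psi_s$ at the slope of $\ell$.

Comparing linear terms shows that the right side equals $\sum_s\zeta_s\partial_s\phi_t(x_S+\zeta)$. By Euler's identity, its quadratic part is twice that of the left side. Hence all second-order Hasse derivatives of $\phi_t$ vanish. A fractional linear function whose second Hasse derivative is zero is affine. So Lemma~\ref{lem:degreeone} shows that $\phi_t$ is a multilinear polynomial, and its mixed second derivatives vanish.
\end{proof}

\begin{proof}[Completion of the proof of Proposition~\ref{prop:pairs}]
Discard all exceptional flags above. At a remaining flag $(z,\ell)$, let $c_u\ne0$ be the value of $h_u$. We have $\kappa_{st}\ne0$ exactly when $s\sim t$. Define the $\F_p$-space
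\[
V=\Bigl\{v\in F:c_tv^{[t]}+\sum_sc_s\kappa_{st}v^{[s]}=0\text{ for all }t\in T\Bigr\}.
\]
All but $O(e)$ points of $P\cap\ell$ lie in $P_G$ and are not zeros of any $h_t|_\ell$. At these points $\phi_t$ takes the value $x^{[t]}$. By Lemma~\ref{lem:linear} and \eqref{eq:orth}, their first coordinates lie in one coset of $V$. In particular $\abs V\ge k/2$.

Since $p^{\max S}\ll e\lesssim k/K$, Lemma~\ref{lem:sparse} applies to each equation defining $V$, with $\delta=\eps/4$. Let $U'=S'\cup T'$ be the component of $\tau$ under the edges $s\sim t$. Then $m(u-\tau)\equiv0\pmod d$ for all $u\in U'$ and some positive integer $m\ll1$. So there is a subfield $E_0$ of bounded index over which all the maps $a^{[\tau]}\mapsto a^{[u]}$, $u\in U'$, are linear.

For $s\in S'$, write $\psi_s=A_s/B_s$ in lowest terms. By Lemma~\ref{lem:degreeone}, these polynomials are multilinear and involve only variables indexed by $T'$. The equations $B_sa^{[s]}=A_s$, evaluated at $a_t=a^{[t]}$, thus have bounded degree in the $E_0$-coordinates of $a^{[\tau]}$. They hold, with $B_s\ne0$, at the slopes of the remaining flags, and there are $\gg\mu$ such slopes. By Lemma~\ref{lem:tangent}, we can choose the flag so that the space
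\[
W=\Bigl\{w\in F:w^{[s]}=\sum_{t\in T'}\kappa_{st}w^{[t]}\text{ for all }s\in S'\Bigr\}
\]
has $\abs W\gg\mu$.

For $v\in V$ and $w\in W$,
\[
\sum_{u\in U'}c_u(vw)^{[u]}=\sum_{t\in T'}w^{[t]}\Bigl(c_tv^{[t]}+\sum_{s\in S'}c_s\kappa_{st}v^{[s]}\Bigr)=0.
\]
So $\langle VW\rangle$ lies in the kernel of a nonzero additive polynomial, and
\[
\abs{\langle VW\rangle}\le p^{\max T}\ll Qf\lesssim n/k\le q/K.
\]
The field $E$ in Lemma~\ref{lem:kneser} is therefore proper, and
\[
\frac{\abs{\langle EV\rangle}}{\abs E}\le\frac{\abs{\langle VW\rangle}}{\abs W}\lesssim\frac n{k\mu}\le\frac eK.
\]
Hence at most $e$ lines over $E$ pass through a given point inside a coset of $\langle EV\rangle$. Each of them supplies at most $M$ sparse partners for that point. Allowing for the $O(e)$ exceptional points, we conclude that $\ell$ contains $O(kMe)$ sparse pairs. Since $k\abs\cL\lesssim\mu n$,
\[
J\abs\cL\ll kMe\abs\cL\lesssim Me\mu n\ll KMn^2/k.
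\]
This is \eqref{eq:goal}.
\end{proof}

\section{Proof of the main theorems}\label{sec:mainproof}

For $X\subseteq F$, put $L_X=\abs X^2/q$.

\begin{lemma}[A criterion for almost all products]\label{lem:criterion}
Fix $0<\gamma<1$ and suppose that $L_A\ge q^\gamma$. Assume the following.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item All but a proportion $O(q^{-\gamma})$ of the pairs of $A$ are $L_A$-sparse.
\item Some $X\subseteq F$ has $\gg\abs X^2$ pairs that are $q^{-\gamma}L_X$-sparse in $X$ and whose differences lie in $A-A$.
\end{enumerate}
Then $\abs{(A-A)(A-A)}\ge q-O(q^{1-\gamma/4})$.
\end{lemma}

\begin{proof}
Put $\delta=\gamma/8$. Given a family of $\gg\abs Y^2$ pairs that are $M$-sparse in $Y\subseteq F$, where $L_Y\ge1$, let $\nu$ be the law of $(b-b')/(a-a')$ for two independent pairs $(a,a'),(b,b')$ of the family. The pair $((a,b),(a',b'))$ is $M$-sparse in $Y\times Y$. So Proposition~\ref{prop:pairs} gives
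\[
\nu(\Xi)\ll q^{\delta/2}\left(\frac{(M\abs\Xi)^{1/2}}{\abs Y}+\frac{\abs\Xi}q\right).
\]
For $\Xi=\{\xi:y<\nu(\xi)\le2y\}$ with $y\ge q^{\delta-1}$, the last term can be absorbed, and $y^2\abs\Xi\ll q^\delta M/\abs Y^2$. Summing over dyadic $y$, we obtain
\begin{equation}\label{eq:tail}
q\sum_{\nu(\xi)>q^{\delta-1}}\nu(\xi)^2\ll q^{2\delta}M/L_Y.
\end{equation}

Let $\nu_0,\nu_1,\nu_2$ be the laws associated with all pairs of $A$, the sparse pairs in (i), and the pairs in (ii). For $\xi\ne0$, Cauchy--Schwarz gives at least $\abs A^4/q$ solutions of $b-b'=\xi(a-a')$ in $A$, of which $\abs A^2$ have $a=a'$. Thus $\nu_0(\xi)\ge(1-1/L_A)/q$. Together with (i), this implies
\[
\sum_\xi(\nu_1(\xi)-1/q)_+\ll q^{-\gamma}.
\]
The $\xi$ with $\nu_2(\xi)\le q^{\delta-1}$ therefore contribute at most $1+O(q^{\delta-\gamma})$ to $q\sum_\xi\nu_1(\xi)\nu_2(\xi)$. By \eqref{eq:tail}, $q\sum_\xi\nu_1(\xi)^2\ll q^{2\delta}$. By Cauchy--Schwarz and \eqref{eq:tail} again, the other $\xi$ contribute $O(q^{2\delta-\gamma/2})$. Hence
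\[
\sum_\xi\nu_1(\xi)\nu_2(\xi)\le\frac{1+O(q^{-\gamma/4})}q.
\]
The left side is the collision probability of the product of a random difference from (i) and an independent one from (ii). Its reciprocal is a lower bound for $\abs{(A-A)(A-A)}$.
\end{proof}

We apply Lemma~\ref{lem:radial} to each subfield of even index $2j$, for which $r^j=\sqrt q$. It shows the following for every $X\subseteq F$.
\begin{quote}
$(\dagger)$ For all but a proportion $O(dL_X^{-1/2})$ of the pairs of $X$, the line spanned over every subfield of even index contains at most $2\sqrt{L_X}$ points of $X$.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\rho=\rho(q)$. We check the hypotheses of Lemma~\ref{lem:criterion} with $\gamma$ small in terms of $\eps$.

\medskip
\noindent\emph{Small subfields of odd index.}
If $\rho\le q^\eps$, then $\rho\le\sqrt{L_A}$. By $(\dagger)$, all but a proportion $O(dq^{-\eps})$ of the pairs of $A$ are $2\sqrt{L_A}$-sparse. Both hypotheses hold with $X=A$.

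\medskip
\noindent\emph{A large subfield of odd index.}
Otherwise $q=\rho^{2j-1}$ with $2\le j\ll1$. Let $E$ be the subfield of order $\rho$. Passing to a subset, assume that $\abs A=\rho^j+1$, and put
\[
M=\rho^{1-1/(2j+2)}.
\]
Call a pair of $X$ \emph{ordinary} if its line over each proper subfield other than $E$ contains at most $M$ points of $X$. The subfields of odd index greater than $2j-1$ have order at most $M$. So, by $(\dagger)$, all but a proportion $O(q^{-\gamma})$ of the pairs of $X$ are ordinary whenever $\rho^j\le\abs X\le2\rho^j$. For these $X$ we also have $M\le q^{-\gamma}L_X$. Ordinary pairs are $\rho$-sparse and $\rho<L_A$, which proves (i).

If at most $\abs A^2/2$ pairs of $A$ span $E$-lines with more than $M$ points of $A$, then (ii) holds with $X=A$. Otherwise we use Lemma~\ref{lem:beck}. Since $M^{j+1}=\rho^{j+1/2}$, some affine $E$-subspace of dimension $j$ contains at least $\abs A/128$ points of $A$. After translating $A$, we may take it to be a linear subspace $V$.

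Because $\abs A>\abs V$, there is a point $v\in A\setminus V$. Put
\[
X=V\cup(v+V).
\]
There are $\abs V\abs{A\cap V}\gg\abs X^2$ pairs in $(v+V)\times V$ whose difference lies in $v-(A\cap V)\subseteq A-A$. The $E$-line through any of them meets $X$ in exactly two points. Those that are ordinary are therefore $M$-sparse, and (ii) follows.

\medskip
\noindent\emph{Sharpness.}
Let $q=r^{2j-1}$ with $j\ge2$, and let $A$ be a $j$-dimensional $\F_r$-subspace. Then $\abs A=\sqrt{qr}$ and $A-A=A$. There are $N=(r^j-1)/(r-1)$ lines through the origin in $A$, and the product of two such lines is a line. By commutativity,
\begin{equation}\label{eq:example}
\abs{AA}\le1+(r-1)\binom{N+1}2=\left(\frac12+O\Bigl(\frac1r\Bigr)\right)q.
\end{equation}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
We may assume $\eps\le1/120$. Theorem~\ref{thm:main} gives the lower bound unless $q=r^3$ and $\abs A\le r^2$. In that case, by Lemma~\ref{lem:MP}, we may also assume that every affine $\F_r$-plane contains at most $\sqrt2\,q^{7/12}$ points of $A$.

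Suppose that $q^{7/12+\eps}\le\abs X\le r^2$ and that every affine $\F_r$-plane contains $O(q^{7/12})$ points of $X$. The second part of Lemma~\ref{lem:beck} gives the following.
\begin{quote}
$(\ddagger)$ For all but a proportion $O(q^{-\eps})$ of the pairs of $X$, the line spanned over $\F_r$ contains at most $q^{1/6+\eps}$ points of $X$.
\end{quote}

If $q$ is not a fifth power, then $\rho'(q)\le q^{1/7}$. Since $L_A\ge q^{1/6+2\eps}$, statements $(\dagger)$ and $(\ddagger)$ show that all but a proportion $O(q^{-\eps})$ of the pairs of $A$ are $q^{-\eps}L_A$-sparse. Lemma~\ref{lem:criterion} applies with $X=A$.

If $q$ is a fifth power, repeat the large-subfield argument with $\abs E=q^{1/5}$ and $j=3$. Then $M=q^{7/40}\ge q^{1/6+\eps}$. The only additional point is that ordinary pairs must also satisfy the bound $M$ over $\F_r$. For $X=A$ this follows from $(\ddagger)$. For $X=V\cup(v+V)$, let $W$ be a two-dimensional $\F_r$-subspace. Since $\abs{A\cap V}\gg\abs V$, some coset of $V\cap W$ contains $\gg\abs{V\cap W}$ points of $A$. Thus $\abs{V\cap W}\ll q^{7/12}$, and $(\ddagger)$ applies to this $X$ as well.

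For sharpness, now let $r=\rho'(q)\ge q^{2\eps}$. Then $q=r^{2j-1}$ with $3\le j\ll1$. Write $F=\F_r(\omega)$ and let $A$ consist of the polynomials in $\omega$ over $\F_r$ of degree less than $j$. Each of the $\binom r{2j-2}$ products of $2j-2$ distinct monic linear polynomials spans a line that is counted at least three times in \eqref{eq:example}. Hence
\[
\abs{(A-A)(A-A)}\le\left(\frac12-\frac2{(2j-2)!}+O\Bigl(\frac1r\Bigr)\right)q<\frac q2.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:cubes}
Let $q=r^3$ be odd and $F=\F_r(\omega)$. Suppose that $B\subseteq\F_r$ is nonempty and that $(B-B)(B-B)$ misses $\lambda$, and hence $-\lambda$. Put $A=B+\omega\F_r$. Then $(A-A)(A-A)$ misses the $r^2+r$ elements $\pm\lambda(1+x\omega)(1+y\omega)$ with $x,y\in\F_r$. By \eqref{eq:example}, it has at most $(r^3-3r)/2<q/2$ elements. Replacing $7/12$ in Theorem~\ref{thm:half} by a smaller exponent would therefore give $(B-B)(B-B)=\F_r$ below the exponent $3/4$ for large primes $r$. We know of no such result.
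\end{remark}

\end{document}
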